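\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate}
\usepackage[UKenglish]{babel}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\dd}{\,\textup{d}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[A Dirichlet principle for the Lyapunov exponent]{A Dirichlet principle for the top Lyapunov exponent of random matrix products}
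\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the top Lyapunov exponent of a symmetric random product in $\SL_d(\C)$ is equal, up to a factor of at most $d-1$, to the infimum of a Dirichlet energy. No positivity, irreducibility or contraction is assumed. It follows that the exponent is monotone and concave as a function of the symmetric law, exactly when $d=2$ and up to polynomial factors in $d$ in general. We also bound the growth of any product of independent matrices from below by a constant times the sum of the exponents of their symmetrised laws. This is a non-stationary Furstenberg theorem whose rate is optimal up to a constant depending only on $d$. The proofs use the Monge--Amp\`ere energy and the Calabi--Yau theorem.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Fix $d\geq 2$. Let $g_1,g_2,\ldots$ be independent invertible $d\times d$ matrices, real or complex, with common law $\mu$, and put $X_N=g_N\cdots g_1$. The \emph{top Lyapunov exponent} of $\mu$ is
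$$\Lambda(\mu)=\lim_{N\to\infty}\Lambda_N(\mu)=\inf_{N\geq 1}\Lambda_N(\mu),\qquad \Lambda_N(\mu)=\frac1N\,\E\log\|X_N\|,$$
where $\|\cdot\|$ is the Euclidean operator norm. It is also the almost sure growth rate of $\|X_N\|$ \cite{fk}. Its estimation is a long-standing problem, which Kingman singled out in \cite{ki}. We work throughout under the following assumption.

\begin{ass}\label{ass}
Every law $\mu$ is a Borel probability measure on the group $G=\{g\in \mathrm{GL}_d(\C):|\det g|=1\}$ such that $\int\log\|g\|\dd\mu(g)<\infty$.
\end{ass}

The condition on the determinant is only a normalisation, since dividing $g$ by $|\det g|^{1/d}$ subtracts $\frac1d\int\log|\det g|\dd\mu$ from the exponent. We write $\check\mu$ for the law of $g_1^{-1}$ and call $\mu$ \emph{symmetric} if $\check\mu=\mu$.

For finite sets of positive matrices, Pollicott \cite{pol} gave an algorithm for $\Lambda$ based on Fredholm determinants. Jurga and Morris \cite{jm} simplified it and made it effective for $d=2$, and they asked what can be done in higher dimensions; see \cite{pol2} for the positive case. These methods need a common contracted cone. Without one, Furstenberg's theorem \cite{fu} gives conditions for $\Lambda$ to be positive, and there are quantitative lower bounds for special classes of laws (see for example \cite{bdq,dr,ls}). There are also general variational formulas. From \cite{fki} one obtains
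\begin{equation}\label{minmax}
\Lambda(\mu)=\inf_\phi\,\sup_{v\neq 0}\int\big(\phi(gv)-\phi(v)\big)\dd\mu(g),
\end{equation}
and bounds of this kind are used numerically in \cite{pj}. Here $\phi$ ranges over all \emph{gauges}, by which we mean smooth functions $\phi\colon\C^d\setminus\{0\}\to\R$ with $\phi(cv)=\phi(v)+\log|c|$. The logarithm of a smooth norm is an example.

The integrand in (\ref{minmax}) changes sign, because matrices can undo one another. For this reason the formula does not answer a basic question: if some of the factors produce growth, how much of that growth can the other factors destroy? In this article we replace the integrand by a \emph{non-negative} quantity. This lets us estimate $\Lambda$ one matrix at a time and compare the exponents of different laws.

Let $\P^{d-1}$ be complex projective space and let $\omega_0$ be its Fubini--Study form, normalised to give lines area one. Our convention is $dd^c=\frac{i}{\pi}\partial\bar\partial$. For a smooth function $u\colon\P^{d-1}\to\R$ put
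\begin{equation}\label{norm}
[u]^2=\sup_T\int du\wedge d^cu\wedge T,
\end{equation}
where $T$ ranges over the smooth closed positive $(d-2,d-2)$-forms with $\int T\wedge\omega_0=1$. This is a variant of the complex Sobolev seminorm of Dinh and Sibony \cite{ds}. When $d=2$ it is the Dirichlet integral $[u]^2=\frac1{2\pi}\int_\C|\nabla u|^2$. The difference of two gauges is a function on $\P^{d-1}$, so we may define the \emph{Dirichlet energy} of $\mu$ by
$$\D(\mu,\phi)=\frac12\int[\phi\circ g-\phi]^2\dd\mu(g),\qquad \D(\mu)=\inf_\phi\D(\mu,\phi).$$
This is a convex minimisation problem which involves a single step of the random product. Our main result is the following.

\begin{thm}\label{main}
Every law $\mu$ satisfies
\begin{equation}\label{lower}
\Lambda(\mu)\geq\frac{2}{d(d-1)}\,\D(\mu).
\end{equation}
If $\mu$ is symmetric then
\begin{equation}\label{two}
\frac{1}{d-1}\,\D(\mu)\leq\Lambda(\mu)\leq(d-1)\,\D(\mu).
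\end{equation}
In particular $\Lambda(\mu)=\D(\mu)$ for every symmetric law in dimension two.
\end{thm}

So the exponent of a symmetric law behaves like the effective conductance of an electrical network. The constants do not depend on the size of the matrices, on their probabilities, or on how close they are to being reducible. The next result gives the analogues of Rayleigh's monotonicity law, of the concavity of conductance, and of the path comparison of Diaconis and Saloff-Coste \cite{dsc}. Put
$$\kappa_d=\tfrac12d(d-1)^2,\qquad\text{so that }\kappa_2=1.$$

\begin{cor}\label{comp}
Let $\nu,\nu_1,\ldots,\nu_k$ be symmetric laws and let $(p_1,\ldots,p_k)$ be a probability vector with $p=\min_ip_i>0$.
\begin{enumerate}[(a)]
\item If a law $\mu$ satisfies $\frac12(\mu+\check\mu)\geq c\nu$, for instance if $\mu\geq c\nu$, then $\Lambda(\mu)\geq c\,\Lambda(\nu)/\kappa_d$.
\item $\Lambda(\sum_ip_i\nu_i)\geq(d-1)^{-2}\sum_ip_i\Lambda(\nu_i)$.
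\item Let $\mu=\sum_ip_i\delta_{A_i}$. If $\nu$ is carried by the group generated by $A_1,\ldots,A_k$, and $|g|$ denotes word length in that group, then
$$\Lambda(\nu)\leq\frac{\kappa_d}{p}\Big(\int|g|^2\dd\nu(g)\Big)\Lambda(\mu).$$
\end{enumerate}
\end{cor}

The upper bound in (\ref{two}) fails without symmetry. For irreducible laws, such as those of positive $2\times 2$ matrices with no common eigenvector, it is recovered by taking several steps at once.

\begin{cor}\label{irr}
Suppose that the support of $\mu$ has no proper non-zero invariant subspace. Then
$$\frac{1}{2(d-1)}\,\Lambda(\mu)\leq\sup_{N\geq1}\frac{\D(\mu^{*N})}{N}\leq\frac{d(d-1)}2\,\Lambda(\mu).$$
If $d=2$ then $\Lambda(\mu)=\sup_N\frac1N\D(\mu^{*N})=\lim_N\frac1N\D(\mu^{*N})$.
\end{cor}

The method also applies when the factors have different laws. In that setting the following is known.

\begin{thm}[Goldsheid \cite{go}; Gorodetski and Kleptsyn \cite{gk}]\label{ggk}
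Let $\mathcal K$ be a compact set of laws on $\SL_d(\R)$. Suppose that for no $\mu\in\mathcal K$ are there probability measures $\zeta,\zeta'$ on real projective space with $g_*\zeta=\zeta'$ for $\mu$-almost every $g$. Then there is $\lambda>0$ such that, for all independent $g_1,g_2,\ldots$ with laws in $\mathcal K$, we have $\E\log\|X_N\|\geq\lambda N$ and almost surely $\liminf\frac1N\log\|X_N\|\geq\lambda$.
\end{thm}

We remove the non-degeneracy hypothesis and identify the correct order of the rate.

\begin{thm}\label{nonstat}
Let $g_1,\ldots,g_N$ be independent with laws $\mu_1,\ldots,\mu_N$. Let $\nu_t=\check\mu_t*\mu_t$ be the law of $h^{-1}g$, where $g$ and $h$ are independent with law $\mu_t$, and put $S_N=\sum_{t=1}^N\Lambda(\nu_t)$.
\begin{enumerate}[(a)]
\item We have
$$\E\log\|g_N\cdots g_1\|\geq\frac{S_N}{4\kappa_d}.$$
If $d=2$ then the right hand side may be replaced by $S_N/2$.
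\item There is $c_d>0$, depending only on $d$, with the following property. For all $M\geq1$ and $\delta>0$ there is $\epsilon=\epsilon(d,M,\delta)>0$ such that, if $\|g_t\|\leq M$ almost surely for all $t$, then
$$\mathrm{Prob}\big(\log\|g_N\cdots g_1\|\leq c_dS_N-\delta N\big)\leq e^{-\epsilon N}.$$
\end{enumerate}
\end{thm}

For a bounded infinite sequence, (b) and the Borel--Cantelli lemma give $\liminf\frac1N(\log\|X_N\|-c_dS_N)\geq0$ almost surely. For the laws in Theorem \ref{ggk}, each $\Lambda(\nu_t)$ is positive by Furstenberg's theorem. The quantity $S_N$ cannot be improved for any law $\mu$: if the laws alternate between $\mu$ and $\check\mu$ then $S_N=N\Lambda(\check\mu*\mu)$ and $\E\log\|X_N\|=S_N/2+o(N)$. Thus (a) is optimal for $d=2$, and both parts are optimal up to a factor depending only on $d$.

We now indicate where the ideas come from. For $d=2$ the seminorm (\ref{norm}) is Hilbertian, and Dinh, Kaufmann and Wu \cite{dkw} used it to prove a spectral gap. In that case $g\mapsto\phi\circ g-\phi$ is a cocycle for an orthogonal representation. The growth of such cocycles along a symmetric random walk is governed by their harmonic part, see \cite[Lemma 2.2]{eo}, and this explains the identity $\Lambda=\D$. For $d\geq3$ the group $\SL_d(\C)$ has property (T), so all such cocycles are bounded \cite{bhv} and this approach is not available. We use instead Aubin's functional \cite{au} and the pluricomplex energy of Berman, Boucksom, Guedj and Zeriahi \cite{bbgz}. The proof of Theorem \ref{nonstat}(a) is a telescoping argument like that of \cite{gk}, with this energy in place of relative entropy.

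In \S\ref{prel} we collect the facts from K\"ahler geometry that we need. Theorem \ref{main} and its corollaries are proved in \S\ref{var}, and Theorem \ref{nonstat} in \S\ref{est}. In \S\ref{eg} we derive an explicit lower bound for finite sets of matrices and examine the sharpness of our results. Some remaining questions are discussed in \S\ref{further}.

\section{Preliminaries}\label{prel}

\subsection{Gauges and the Sobolev seminorm}

Let $\rho$ be a continuous representation of $G$ on a finite-dimensional Hermitian space $W$, in which scalar matrices act by scalars of modulus one. Let $Y\subseteq\P(W)$ be a $G$-invariant connected compact complex submanifold of dimension $n\geq1$. We will need only two cases: $Y=\P^{d-1}$, and the flag manifold in \S\ref{flag} and \S\ref{ld}. We usually omit $\rho$ from the notation.

A \emph{gauge on $Y$} is a smooth real function on the punctured cone over $Y$ with $\phi(cv)=\phi(v)+\log|c|$. The form $\omega_\phi=dd^c\phi$ descends to $Y$, and its cohomology class does not depend on $\phi$. We call $\phi$ \emph{positive} if $\omega_\phi$ is a K\"ahler form. The positive gauges form a convex set which is preserved by $\phi\mapsto\phi\circ g$. The basic example is $\phi_0(v)=\log\|v\|$, whose form is $\omega_0$.

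All integrals of top-degree forms over $Y$ will be divided by the degree of $Y$. Then $\MA(\psi)=\omega_\psi^n$ is a probability measure for each positive gauge $\psi$, and
$$\MA(\psi\circ g^{-1})=g_*\MA(\psi).$$
We put $\eta_0=\MA(\phi_0)$. If $\psi$ is positive then the Laplacian of $\psi-\phi_0$ with respect to $\omega_0$ is bounded below independently of $\psi$. Green's formula therefore gives a constant $C_0$, depending only on $Y$, such that
\begin{equation}\label{green}
\sup_Y(\psi-\phi_0)\leq\int(\psi-\phi_0)\dd\eta_0+C_0 .
\end{equation}

For smooth $u\colon Y\to\R$ we define $[u]$ by (\ref{norm}), using forms $T$ of bidegree $(n-1,n-1)$ on $Y$. For each positive $T$ the expression $\int du\wedge d^cv\wedge T$ is a non-negative symmetric bilinear form in $u$ and $v$, so it obeys the Cauchy--Schwarz inequality. Hence $[\,\cdot\,]$ is a seminorm, and it is bounded by a multiple of $\|du\|_\infty$. The mass $\int T\wedge\omega_0$ of a closed form depends only on the class of $\omega_0$, which $G$ preserves. Consequently
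$$[u\circ g]=[u]\qquad\text{for all }g\in G.$$

\subsection{The Monge--Amp\`ere energy}

The material of this subsection is standard, see \cite{bbgz,gz}. Let $\psi$ and $\psi'$ be positive gauges and let $u=\psi'-\psi$. For $0\leq j\leq n$ put $e_j=\int u\,\omega_{\psi'}^j\wedge\omega_\psi^{n-j}$, and define
$$E(\psi',\psi)=\frac1{n+1}\sum_{j=0}^ne_j,\qquad I(\psi,\psi')=e_0-e_n=\int u\,\big(\MA(\psi)-\MA(\psi')\big).$$
Aubin's functional $I$ is symmetric in its arguments. Both functionals are unchanged if both gauges are composed with the same $g\in G$. The form $S=\sum_{j=0}^{n-1}\omega_{\psi'}^j\wedge\omega_\psi^{n-1-j}$ is closed and positive, it has mass $n$, and
\begin{equation}\label{S}
\MA(\psi')-\MA(\psi)=dd^cu\wedge S,\qquad I(\psi,\psi')=\int du\wedge d^cu\wedge S .
\end{equation}

The derivative of $E(\psi',\psi)$ with respect to $\psi'$ is the measure $\MA(\psi')$, whatever $\psi$ may be. Hence $E(\psi',\psi)=E(\psi')-E(\psi)$, where $E(\psi):=E(\psi,\phi_0)$.

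\begin{lma}\label{energy}
For all positive gauges $\psi,\psi'$ and all $g\in G$ we have $E(\psi\circ g)=E(\psi)$ and
\begin{equation}\label{concave}
E(\psi')-E(\psi)\leq\int(\psi'-\psi)\,\MA(\psi)-\frac{I(\psi,\psi')}{n+1}.
\end{equation}
\end{lma}

\begin{proof}
Since $E(\psi'\circ g,\psi\circ g)=E(\psi',\psi)$, the number $\chi(g)=E(\psi\circ g)-E(\psi)$ does not depend on $\psi$. Therefore $\chi\colon G\to\R$ is a homomorphism. It vanishes on scalar matrices and on the perfect group $\SL_d(\C)$, so it is zero.

By Stokes' theorem, $e_j-e_{j+1}=\int du\wedge d^cu\wedge\omega_{\psi'}^j\wedge\omega_\psi^{n-1-j}\geq0$. Thus $\sum_je_j\leq ne_0+e_n=(n+1)e_0-I(\psi,\psi')$, which is (\ref{concave}).
\end{proof}

\subsection{The Calabi--Yau theorem and the energy of a measure}

Let $\V$ be the set of probability measures on $Y$ with a smooth, strictly positive density.

\begin{thm}[Yau \cite{yau}]\label{cy}
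For every $\eta\in\V$ there is a positive gauge $\psi$, unique up to an additive constant, such that $\MA(\psi)=\eta$.
\end{thm}

We call $\psi$ a \emph{potential} of $\eta$. If $\eta,\eta'\in\V$ have potentials $\psi,\psi'$ then we write $I(\eta,\eta')=I(\psi,\psi')$. Following \cite{bbgz}, put
$$F(\psi,\eta)=E(\psi)-\int(\psi-\phi_0)\dd\eta,\qquad E^*(\eta)=\sup_{\psi\text{ positive}}F(\psi,\eta).$$
Each $F(\psi,\cdot)$ is affine and weakly continuous, so $E^*$ is convex and lower semicontinuous. Also $E^*\geq F(\phi_0,\cdot)=0$. If $\tau$ is a compactly supported law and $\eta\in\V$, then $\tau*\eta=\int g_*\eta\dd\tau(g)$ again belongs to $\V$.

\begin{lma}\label{dual}
Let $\eta,\eta'\in\V$ and let $\psi$ be a potential of $\eta$.
\begin{enumerate}[(a)]
\item $E^*(\eta)=F(\psi,\eta)$ and $E^*(\eta')\geq F(\psi,\eta')+\frac1{n+1}I(\eta,\eta')$.
\item $E^*(g_*\eta)=E^*(\eta)+\int(\phi_0\circ g-\phi_0)\dd\eta$ for all $g\in G$.
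\item $I(\eta_0,\tau*\eta_0)\leq(n+1)\int\log\|\rho(g)\|\dd\tau(g)$ for every compactly supported law $\tau$.
\item $\big|\int a\dd\eta'-\int a\dd\eta\big|\leq[a]\sqrt{nI(\eta,\eta')}$ for every smooth $a\colon Y\to\R$.
\end{enumerate}
\end{lma}

\begin{proof}
Inequality (\ref{concave}) says that $F(\psi',\eta)\leq F(\psi,\eta)-\frac1{n+1}I(\psi,\psi')$ for every positive $\psi'$. This gives the first claim in (a), and the second follows on exchanging the roles of $\eta$ and $\eta'$.

By Lemma \ref{energy} we have $F(\psi',g_*\eta)=F(\psi'\circ g,\eta)+\int(\phi_0\circ g-\phi_0)\dd\eta$. Taking the supremum over $\psi'$ gives (b).

Part (a) with $\psi=\phi_0$ shows that $E^*(\eta_0)=0$ and that $I(\eta_0,\tau*\eta_0)\leq(n+1)E^*(\tau*\eta_0)$. Now (c) follows from the convexity of $E^*$ and (b).

Finally, by (\ref{S}) the left hand side of (d) equals $|\int da\wedge d^cu\wedge S|$. Since $S$ has mass $n$ we have $\int da\wedge d^ca\wedge S\leq n[a]^2$, and the Cauchy--Schwarz inequality gives (d).
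\end{proof}

\section{A variational formula for $\Lambda$}\label{var}

In this section $Y=\P^{d-1}$ and $n=d-1$. We write $f\cdot v=\sum_if_iv_i$ for the bilinear pairing on $\C^d$. The transpose of $g$ is denoted by $g^\T$, and $\mu^\T$ is the image of $\mu$ under transposition. Reversing the order of the factors shows that $\Lambda_N(\mu^\T)=\Lambda_N(\mu)$.

\subsection{From measures to gauges}

For $\theta\in\V$ define its logarithmic potential by
$$U_\theta(v)=\int\log\frac{|f\cdot v|}{\|f\|}\dd\theta(f).$$
By unitary invariance $U_{\eta_0}-\phi_0$ is constant. Since $f\cdot gv=g^\T f\cdot v$, we also have
\begin{equation}\label{equiv}
U_\theta\circ g=U_{(g^\T)_*\theta}+\text{constant}.
\end{equation}
For $d\geq3$ the gauge $U_\theta$ is in general not a potential of $\theta$ in the sense of Theorem \ref{cy}. The following inequality links the two notions and is the key step of the proof.

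\begin{prop}\label{radon}
For all $\theta,\theta'\in\V$ the functions $U_\theta$ and $U_{\theta'}$ are gauges, and
$$[U_{\theta'}-U_\theta]^2\leq n\,I(\theta,\theta').$$
\end{prop}

\begin{proof}
By (\ref{S}) we may write $\theta'-\theta=dd^cw\wedge S$ and $I(\theta,\theta')=\int dw\wedge d^cw\wedge S$. Here $w$ is smooth, and $S$ is a closed form of mass $n$ which is a sum of products of K\"ahler forms. Put $u=U_{\theta'}-U_\theta$.

For fixed $v$ let $H_v$ be the hyperplane $\{f:f\cdot v=0\}$. By the Poincar\'e--Lelong formula, applying $dd^c$ to $f\mapsto\log(|f\cdot v|/\|f\|)$ gives the current of integration over $H_v$ minus $\omega_0$. Hence
\begin{equation}\label{fibre}
u(v)=\int_{H_v}wS-\int wS\wedge\omega_0 ,
\end{equation}
and the last term does not depend on $v$.

Consider the incidence manifold
$$Z=\{(v,f)\in\P^n\times\P^n:f\cdot v=0\},$$
which has dimension $2n-1$. Its two projections to $\P^n$ are holomorphic submersions whose fibres are hyperplanes. By (\ref{fibre}), $u$ is a constant plus the integral of a smooth form along the fibres of the first projection, so $u$ is smooth. Taking $\theta=\eta_0$ shows that $U_{\theta'}$ is a gauge.

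Let $T$ be as in (\ref{norm}) and put $A=\int du\wedge d^cu\wedge T$. We pull back $u$ and $T$ to $Z$ by the first projection, and $w$ and $S$ by the second. By (\ref{fibre}) and two applications of Stokes' theorem,
$$A=-\int_{\P^n}u\,dd^cu\wedge T=-\int_Zw\,dd^cu\wedge T\wedge S=\int_Zdw\wedge d^cu\wedge T\wedge S .$$
The form $T\wedge S$ on $Z$ is positive and has bidegree $(2n-2,2n-2)$. The Cauchy--Schwarz inequality therefore gives
$$A^2\leq\Big(\int_Zdw\wedge d^cw\wedge S\wedge T\Big)\Big(\int_Zdu\wedge d^cu\wedge T\wedge S\Big).$$
As $T$ and $S$ are closed, their integrals over any hyperplane are equal to their masses, which are $1$ and $n$. Integrating along the fibres of the two projections, we see that the first factor is $I(\theta,\theta')$ and the second is $nA$. Thus $A\leq nI(\theta,\theta')$.
\end{proof}

Combining this with Lemma \ref{dual}(c) and (\ref{equiv}), we obtain for every compactly supported law $\tau$ and every $g\in G$ the bounds
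\begin{equation}\label{crude}
[U_{\tau*\eta_0}-\phi_0]^2\leq nd\int\log\|h\|\dd\tau(h),\qquad[\phi_0\circ g-\phi_0]^2\leq nd\log\|g\| .
\end{equation}

\subsection{Almost stationary measures}

A stationary measure may be too singular to have finite energy, so we use smooth approximations to one.

\begin{lma}\label{stat}
Let $\mu$ have compact support, let $N\geq1$ and put $\eta=\frac1N\sum_{t=0}^{N-1}\mu^{*t}*\eta_0$. Then
\begin{equation}\label{prod}
\int I(\eta,g_*\eta)\dd\mu(g)\leq d\Big(\Lambda_N(\mu)+\frac{C_0}N\Big),
\end{equation}
and if $\mu$ is symmetric then the factor $d$ may be replaced by $2$. Moreover every gauge $\phi$ satisfies
\begin{equation}\label{drift}
\iint(\phi\circ g-\phi)\dd\eta\dd\mu(g)\geq\Lambda_N(\mu)-\frac{C_0+2\|\phi-\phi_0\|_\infty}{N}.
\end{equation}
\end{lma}

\begin{proof}
For any gauge $\phi=\phi_0+u$ the sum over $t$ telescopes, and we obtain
\begin{equation}\label{tele}
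\iint(\phi\circ g-\phi)\dd\eta\dd\mu(g)=\frac1N\,\E\int\big(\phi_0\circ X_N-\phi_0+u\circ X_N-u\big)\dd\eta_0 .
\end{equation}
By (\ref{green}), the integral $\int(\phi_0\circ X_N-\phi_0)\dd\eta_0$ lies between $\log\|X_N\|-C_0$ and $\log\|X_N\|$. This proves (\ref{drift}).

Now let $\psi=\phi_0+u$ be a potential of $\eta$ and put $J(g)=\int(\psi\circ g-\psi)\dd\eta$. By (\ref{green}) we have $\int(u\circ X_N-u)\dd\eta_0\leq C_0$, so (\ref{tele}) gives
$$\int J(g)\dd\mu(g)\leq\Lambda_N(\mu)+\frac{C_0}N .$$
By invariance $I(\eta,g_*\eta)=I(\psi,\psi\circ g)$. Lemma \ref{energy} with $\psi'=\psi\circ g$ shows that this is at most $d\cdot J(g)$, which proves (\ref{prod}). For the symmetric case we use instead the identity
$$I(\psi,\psi\circ g)=\int(\psi\circ g-\psi)\dd\eta-\int(\psi\circ g-\psi)\dd(g^{-1})_*\eta=J(g)+J(g^{-1}).\qedhere$$
\end{proof}

This yields explicit gauges of small energy.

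\begin{prop}\label{explicit}
Let $\mu$ have compact support and put $\phi^{(N)}(v)=\frac1N\sum_{t=0}^{N-1}\E\log\|X_tv\|$, where $X_0$ is the identity. Then
$$\D(\mu,\phi^{(N)})\leq\frac{nd}2\Big(\Lambda_N(\mu)+\frac{C_0}N\Big),$$
and if $\mu$ is symmetric then $nd/2$ may be replaced by $n$. Moreover $[\phi^{(N)}-\phi_0]^2\leq ndN\int\log\|g\|\dd\mu(g)$.
\end{prop}

\begin{proof}
Let $\theta=\frac1N\sum_{t=0}^{N-1}(\mu^\T)^{*t}*\eta_0$. By (\ref{equiv}) and linearity, $U_\theta-\phi^{(N)}$ is constant. By (\ref{equiv}) and Proposition \ref{radon},
$$[\phi^{(N)}\circ g-\phi^{(N)}]^2\leq nI\big(\theta,(g^\T)_*\theta\big).$$
We integrate this and apply Lemma \ref{stat} to $\mu^\T$. The last claim follows from (\ref{crude}).
\end{proof}

\subsection{Proof of Theorem \ref{main}}

To treat unbounded supports, let $\mu^K$ be the law obtained from $\mu$ by replacing $g$ with the identity whenever $\max(\|g\|,\|g^{-1}\|)>K$. This operation preserves symmetry. For fixed $N$, dominated convergence gives $\Lambda_N(\mu^K)\to\Lambda_N(\mu)$ as $K\to\infty$.

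\begin{lma}\label{trunc}
Let $g$ be a random matrix with law $\mu$. Let $\Omega_K$ be events whose probability tends to one, and let $\phi_K$ be gauges with $\sup_K[\phi_K-\phi_0]<\infty$. Then
$$2\D(\mu)\leq\liminf_{K\to\infty}\E\big(\mathbf 1_{\Omega_K}[\phi_K\circ g-\phi_K]^2\big).$$
\end{lma}

\begin{proof}
We have $[\phi_K\circ g-\phi_K]\leq2[\phi_K-\phi_0]+[\phi_0\circ g-\phi_0]$. By (\ref{crude}) the square of this is at most $C(1+\log\|g\|)$, with $C$ independent of $K$. This bound is integrable, so the contribution of the complement of $\Omega_K$ to $\D(\mu,\phi_K)$ tends to zero.
\end{proof}

Fix $N$ and let $\phi_K$ be the gauge which Proposition \ref{explicit} associates to $\mu^K$. Apply Lemma \ref{trunc}, taking $\Omega_K$ to be the event that $g$ is not replaced. This gives $\D(\mu)\leq\frac{nd}2(\Lambda_N(\mu)+C_0/N)$, with $n$ in place of $\frac{nd}2$ if $\mu$ is symmetric. Letting $N\to\infty$ proves (\ref{lower}) and the first inequality in (\ref{two}).

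For the second inequality, let $\mu$ be symmetric and let $\phi$ be any gauge. Let $\eta$ be the measure which Lemma \ref{stat} associates to $\mu^K$ and $N$. We have
$$\int(\phi\circ g^{-1}-\phi)\dd\eta=-\int(\phi\circ g-\phi)\dd(g^{-1})_*\eta .$$
Using in turn the symmetry of $\mu^K$, Lemma \ref{dual}(d), the Cauchy--Schwarz inequality and Lemma \ref{stat}, we find that
\begin{align*}
\iint(\phi\circ g-\phi)\dd\eta\dd\mu^K(g)&=\frac12\iint(\phi\circ g-\phi)\dd\big(\eta-(g^{-1})_*\eta\big)\dd\mu^K(g)\\
&\leq\frac{\sqrt n}2\int[\phi\circ g-\phi]\sqrt{I(\eta,g_*\eta)}\dd\mu^K(g)\\
&\leq\sqrt{n\,\D(\mu,\phi)\big(\Lambda_N(\mu^K)+C_0/N\big)} .
\end{align*}
We bound the left hand side from below by (\ref{drift}), let $K\to\infty$, and then let $N\to\infty$. The result is $\Lambda(\mu)\leq\sqrt{n\D(\mu,\phi)\Lambda(\mu)}$. Hence $\Lambda(\mu)\leq n\D(\mu,\phi)$ for every $\phi$, which completes the proof. \qed

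\subsection{Proofs of the corollaries}

By invariance of the seminorm we have $[\phi\circ g^{-1}-\phi]=[\phi\circ g-\phi]$. Therefore $\D(\mu)=\D(\frac12(\mu+\check\mu))$ for every law $\mu$.

\begin{proof}[Proof of Corollary \ref{comp}]
In (a) we have $\D(\mu)\geq c\D(\nu)$, because the integrand is non-negative. In (b) we have $\D(\sum p_i\nu_i)\geq\sum p_i\D(\nu_i)$, because $\D$ is an infimum of linear functions. In (c) the triangle inequality and invariance give
$$[\phi\circ g-\phi]^2\leq|g|^2\max_i[\phi\circ A_i-\phi]^2\leq\frac{2|g|^2}{p}\,\D(\mu,\phi),$$
so that $\D(\nu)\leq p^{-1}\D(\mu)\int|g|^2\dd\nu$. Each claim now follows from Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{irr}]
The upper bound is (\ref{lower}) applied to $\mu^{*N}$. For an irreducible law, $\frac1N\E\log\|X_Nv\|$ converges to $\Lambda(\mu)$ uniformly over unit vectors $v$, see \cite{fki} or \cite[Chapter 4]{bq}. The same holds for $\check\mu$. So the symmetric law $\tau_N=\frac12(\mu^{*N}+\check\mu^{*N})$ satisfies
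$$(d-1)\D(\mu^{*N})\geq\Lambda(\tau_N)\geq\inf_{\|v\|=1}\int\log\|gv\|\dd\tau_N(g)=\frac N2\big(\Lambda(\mu)+\Lambda(\check\mu)\big)+o(N).$$
It remains to note that $\Lambda(\check\mu)\geq0$, and that $\Lambda(\check\mu)=\Lambda(\mu)$ when $d=2$.
\end{proof}

\section{Estimates for non-stationary products}\label{est}

We now prove Theorem \ref{nonstat}. The idea is to follow the energy $E^*$ of the law of a random direction. Applying a matrix changes this energy by the average logarithmic expansion. Averaging over the matrix then dissipates at least a fixed multiple of $\Lambda(\nu_t)$. Since the energy starts at zero and is never negative, the total expansion is at least the total dissipation.

\subsection{Estimates on the mean}

Let $Y=\P^{d-1}$ and $n=d-1$. Fix $K$ and define $\eta_t=\mu_t^K*\eta_{t-1}$ for $1\leq t\leq N$. Put
$$b_t^K=\int I(\eta_t,g_*\eta_{t-1})\dd\mu_t^K(g).$$
Apply Lemma \ref{dual}(a) with $\eta=\eta_t$ and $\eta'=g_*\eta_{t-1}$, and integrate over $g$. Since $F(\psi,\cdot)$ is affine, this and Lemma \ref{dual}(b) give
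\begin{align*}
\frac{b_t^K}d&\leq\int E^*(g_*\eta_{t-1})\dd\mu_t^K(g)-E^*(\eta_t)\\
&=E^*(\eta_{t-1})-E^*(\eta_t)+\iint(\phi_0\circ g-\phi_0)\dd\eta_{t-1}\dd\mu_t^K(g).
\end{align*}
Let $X_N^K$ be the product of the truncated matrices. Summing over $t$, and using $E^*(\eta_0)=0\leq E^*(\eta_N)$, we obtain
\begin{equation}\label{sum}
\frac1d\sum_{t=1}^Nb_t^K\leq\E\int(\phi_0\circ X_N^K-\phi_0)\dd\eta_0\leq\E\log\|X_N^K\| .
\end{equation}
The right hand side tends to $\E\log\|X_N\|$ as $K\to\infty$.

Now fix $t$ and let $\phi_K=U_{\eta_{t-1}}$. By (\ref{equiv}) and Proposition \ref{radon},
$$\int[\phi_K\circ g^\T-U_{\eta_t}]^2\dd\mu_t^K(g)\leq nb_t^K .$$
Since $[\phi_K\circ(h^{-1}g)^\T-\phi_K]=[\phi_K\circ g^\T-\phi_K\circ h^\T]$, the triangle inequality yields
\begin{equation}\label{four}
\iint[\phi_K\circ(h^{-1}g)^\T-\phi_K]^2\dd\mu_t^K(g)\dd\mu_t^K(h)\leq4nb_t^K .
\end{equation}
By (\ref{crude}), $[\phi_K-\phi_0]$ is bounded independently of $K$. We may therefore apply Lemma \ref{trunc} to $(h^{-1}g)^\T$, taking $\Omega_K$ to be the event that neither $g$ nor $h$ is replaced. The law $\nu_t^\T$ is symmetric, so Theorem \ref{main} gives
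$$\Lambda(\nu_t)=\Lambda(\nu_t^\T)\leq n\D(\nu_t^\T)\leq2n^2\liminf_{K\to\infty}b_t^K .$$
Together with (\ref{sum}) this shows that $S_N\leq2dn^2\,\E\log\|X_N\|$, and $2dn^2=4\kappa_d$.

When $d=2$ the seminorm comes from an inner product. The left hand side of (\ref{four}) is then twice a variance, so the constant $4$ in (\ref{four}) can be replaced by $2$. This proves Theorem \ref{nonstat}(a).

\subsection{Test gauges on the flag manifold}\label{flag}

For part (b) we need a gauge which grows on average at \emph{every} point. On $\P^{d-1}$ this is impossible when there is an invariant subspace with slow growth, so we pass to flags.

For the rest of this section let $W=\bigotimes_{k=1}^{d-1}\bigwedge^k\C^d$, and let $Y\subseteq\P(W)$ be the manifold of complete flags, embedded by the Pl\"ucker and Segre maps. Its dimension is $n=d(d-1)/2$. For $g\in G$ we have $|\det\rho(g)|=1$ and $\|\rho(g)\|\leq\|g\|^n$. Put $B=2n(\dim W-1)$.

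\begin{lma}\label{test}
Let $\nu$ be a symmetric law with compact support and let $\delta>0$. Then there is a gauge $\phi$ on $Y$ such that
$$\min_{y\in Y}\int(\phi\circ g-\phi)(y)\dd\nu(g)>\Lambda(\nu)-\delta,\qquad\int[\phi\circ g-\phi]^2\dd\nu(g)<B\big(\Lambda(\nu)+\delta\big).$$
\end{lma}

\begin{proof}
Let $\phi^{(N)}$ be the gauge on $\P(W)$ which Proposition \ref{explicit} associates to the symmetric law $\rho_*\nu$. We show that its restriction to $Y$ has both properties when $N$ is large.

Restriction to $Y$ does not increase the seminorm. Indeed, a form $T$ on $Y$ as in (\ref{norm}) defines a closed positive current of bidimension $(1,1)$ and mass one on $\P(W)$. Convolution over the unitary group of $W$ exhibits this current as a weak limit of smooth closed positive forms of mass one. Since $\Lambda_N(\rho_*\nu)\leq n\Lambda_N(\nu)$, the second property follows from Proposition \ref{explicit}.

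For the first property write $\sigma(g,y)=(\phi_0\circ g-\phi_0)(y)$, and let $X_N$ denote the random product with law $\nu^{*N}$. We claim that for each $y\in Y$, almost surely,
\begin{equation}\label{claim}
\lim_{N\to\infty}\tfrac1N\sigma(X_N,y)\geq\Lambda(\nu).
\end{equation}
Let $v_k\in\bigwedge^k\C^d$ represent the $k$-dimensional subspace of the flag $y$, and let $s_k$ be the exponential growth rate of $\|(\bigwedge^kX_N)v_k\|$. Then $s_0=s_d=0$, and the limit in (\ref{claim}) is $s_1+\cdots+s_{d-1}$.

By the theorem of Furstenberg and Kifer \cite{fki}, the growth rate of a fixed non-zero vector is almost surely equal to the top exponent of the restriction to some invariant subspace $L$. That exponent is at least $(\dim L)^{-1}\int\log|\det g|_L|\dd\nu(g)$, which is zero by symmetry. Hence every $s_k$ is non-negative. By Oseledets' theorem \cite{os}, the differences $s_k-s_{k-1}$ are the $d$ Lyapunov exponents of $\nu$ in some order. One of them equals $\Lambda(\nu)$, so some $s_k$ is at least $\Lambda(\nu)$. This proves (\ref{claim}).

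Now $\int(\phi^{(N)}\circ g-\phi^{(N)})(y)\dd\nu(g)=\frac1N\E\,\sigma(X_N,y)$. If this is minimised at $y_N$, then the minimum equals $\iint\sigma\dd\nu\dd\zeta_N$, where $\zeta_N=\frac1N\sum_{t=0}^{N-1}\nu^{*t}*\delta_{y_N}$. Every weak limit $\zeta$ of the measures $\zeta_N$ is $\nu$-stationary. By (\ref{claim}) and bounded convergence,
$$\iint\sigma\dd\nu\dd\zeta=\lim_{N\to\infty}\int\tfrac1N\E\,\sigma(X_N,y)\dd\zeta(y)\geq\Lambda(\nu).$$
So the minimum exceeds $\Lambda(\nu)-\delta$ for all large $N$.
\end{proof}

\begin{lma}\label{functions}
Given $M\geq 1$ and $\delta>0$ there is a constant $C$ with the following property. For each law $\mu$ supported in $\{\|g\|\leq M\}$ there are a number $\ell>\Lambda(\check\mu*\mu)-\delta$ and smooth functions $a_g\colon Y\to\R$, depending smoothly on $g$, such that for all $y\in Y$
$$\int a_g(y)\dd\mu(g)=0,\qquad\int a_g(gy)\dd\mu(g)\geq\frac{\ell-\delta}B,\qquad\int[a_g]^2\dd\mu(g)\leq\frac{\ell+\delta}B,$$
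and such that $\|a_g\|_\infty\leq C$ and $[a_g]^2\leq C$ whenever $\|g\|\leq M$.
\end{lma}

\begin{proof}
These laws form a weakly compact set. Given one of them, put $\nu=\check\mu*\mu$ and $\ell=\Lambda(\nu)$, and choose $\phi$ by Lemma \ref{test}. Then
\begin{equation}\label{three}
\min_Y\int(\phi\circ g-\phi)\dd\nu>\ell-\delta,\quad\int[\phi\circ g-\phi]^2\dd\nu<B(\ell+\delta),\quad\Lambda(\nu)<\ell+\delta .
\end{equation}
With $\phi$ and $\ell$ fixed, these inequalities persist under small perturbations of $\mu$. For the first two this is by continuity. For the third it is because $\Lambda=\inf_N\Lambda_N$ is upper semicontinuous. By compactness there is a finite list of pairs $(\phi,\ell)$ such that every $\mu$ satisfies (\ref{three}) for one of them.

Given $\mu$, choose such a pair and define
$$a_g=\frac1B\int\big(\phi\circ h^{-1}-\phi\circ g^{-1}\big)\dd\mu(h).$$
The first required property is clear. The second holds because $a_g\circ g=\frac1B\int(\phi\circ h^{-1}g-\phi)\dd\mu(h)$. The third follows from the same identity, together with the invariance and convexity of $[\,\cdot\,]^2$. The constant $C$ exists because the list is finite.
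\end{proof}

\subsection{Estimates on the lower tail}\label{ld}

We prove Theorem \ref{nonstat}(b) with $c_d=1/(n^2(n+1)B)$, and with $2\delta$ in place of $\delta$. Let $C$ be given by Lemma \ref{functions}, and let $\ell_t$ and $a_{t,g}$ be the data which that lemma associates to $\mu_t$. Choose $\epsilon>0$ with $5C\sqrt{2\epsilon}\leq\delta/B$.

Suppose for a contradiction that the event $\{\log\|X_N\|\leq c_dS_N-2\delta N\}$ has probability greater than $e^{-\epsilon N}$. Let $Q$ be the law of $(g_1,\ldots,g_N)$ conditioned on this event. All expectations and conditional laws below refer to $Q$.

Let $\mu_t^-$ be the conditional law of $g_t$ given $g_1,\ldots,g_{t-1}$. Let $\mu_t^+$ be its conditional law given the $\sigma$-algebra $\F_t$ generated by $g_{t+1},\ldots,g_N$. Put $r_t^\pm=\E\|\mu_t^\pm-\mu_t\|_1$, where $\|\cdot\|_1$ is the total variation norm. The relative entropy of $Q$ with respect to $\mu_1\times\cdots\times\mu_N$ is less than $\epsilon N$. We apply the chain rule for relative entropy in each of the two orders. Pinsker's inequality then gives $\sum_t(r_t^\pm)^2\leq2\epsilon N$, and hence
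\begin{equation}\label{pinsker}
\sum_{t=1}^Nr_t^\pm\leq N\sqrt{2\epsilon}.
\end{equation}

Let $y_0\in Y$ have law $\eta_0$ and be independent of the matrices, and put $y_t=X_ty_0$. Let $\eta_t$ be the conditional law of $y_t$ given $\F_t$. It has the form $\tau*\eta_0$ with $\tau$ supported in $\{\|g\|\leq M^t\}$, so it belongs to $\V$ and $E^*(\eta_t)$ is bounded. The conditional law of $y_t$ given $\F_{t-1}$ is $\eta_t'=(g_t)_*\eta_{t-1}$, and $\E(\eta_t'\mid\F_t)=\eta_t$.

If $\psi$ is a potential of $\eta_t$, then parts (a) and (d) of Lemma \ref{dual} show that for every smooth function $a$,
$$n(n+1)\big(E^*(\eta_t')-F(\psi,\eta_t')\big)\geq nI(\eta_t,\eta_t')\geq2\int a\dd\eta_t'-2\int a\dd\eta_t-[a]^2 .$$
Take $a=a_{t,g_t}$ and average the two outer expressions with $g_{t+1},\ldots,g_N$ held fixed. Under this averaging $F(\psi,\eta_t')$ becomes $F(\psi,\eta_t)=E^*(\eta_t)$. Taking expectations, we obtain
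\begin{equation}\label{gap}
n(n+1)\,\E\big(E^*(\eta_t')-E^*(\eta_t)\big)\geq2\,\E\,a_{t,g_t}(g_ty_{t-1})-2\,\E\int a_{t,g_t}\dd\eta_t-\E\,[a_{t,g_t}]^2 .
\end{equation}

We estimate the three terms using Lemma \ref{functions}. The point $y_{t-1}$ depends only on $y_0,g_1,\ldots,g_{t-1}$. Conditioning on these variables gives
$$\E\,a_{t,g_t}(g_ty_{t-1})\geq\frac{\ell_t-\delta}B-Cr_t^-,\qquad\E\,[a_{t,g_t}]^2\leq\frac{\ell_t+\delta}B+Cr_t^- .$$
The measure $\eta_t$ is $\F_t$-measurable, and conditioning on $\F_t$ gives $\E\int a_{t,g_t}\dd\eta_t\leq Cr_t^+$. Since $\ell_t>\Lambda(\nu_t)-\delta$, the right hand side of (\ref{gap}) is at least
$$\frac{\Lambda(\nu_t)-4\delta}B-3Cr_t^--2Cr_t^+ .$$

On the other hand, Lemma \ref{dual}(b) gives
$$\sum_{t=1}^N\E\big(E^*(\eta_t')-E^*(\eta_t)\big)=\E\,(\phi_0\circ X_N-\phi_0)(y_0)-E^*(\eta_N)\leq n\,\E\log\|X_N\| .$$
We now sum (\ref{gap}) over $t$ and use (\ref{pinsker}) and the choice of $\epsilon$. As $c_d\leq\frac14$, we conclude that
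$$\E\log\|X_N\|\geq c_d(S_N-5\delta N)>c_dS_N-2\delta N .$$
This contradicts the definition of $Q$, and Theorem \ref{nonstat} is proved. \qed

\section{Examples}\label{eg}

We first use Corollary \ref{comp} to obtain an effective lower bound for finite sets of matrices in any dimension, with no invariant cone. It involves three explicit constants: the smallest probability $p$, the maximal growth rate $R$, and a constant $L$ which measures how far the matrices are from being reducible.

\begin{prop}\label{eff}
Let $\mu=\sum_{i=1}^kp_i\delta_{A_i}$ with $p=\min_ip_i>0$, and suppose that the joint spectral radius $e^R$ of $\{A_1,\ldots,A_k\}$ is greater than one. Let $s_1,\ldots,s_q$ be words of length at most $m$ in the matrices $A_i^{\pm1}$, where $m\geq1$, and let $L\geq mR$. Suppose that $\|s_j^{\pm1}\|\leq e^L$ for all $j$. Suppose also that for all unit vectors $f$ and $v$ we have $|f\cdot s_jv|\geq e^{-L}$ for at least three quarters of the indices $j$. Then
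$$\Lambda(\mu)\geq\frac{pR^2}{181\,\kappa_dL}.$$
If the matrices are real then only real vectors $f$ and $v$ need be considered.
\end{prop}

\begin{proof}
Let $K=\lceil16L/R\rceil$. There is a product $h$ of $K$ of the matrices $A_i$ with $\log\|h\|\geq KR\geq16L$. Let $\nu$ be the symmetric law of $s_j^{-1}h^{\pm1}s_j$, where the index and the sign are chosen uniformly and independently.

Choose a unit vector $f$ with $\|hw\|\geq\|h\|\,|f\cdot w|$ for all $w$, and let $v$ be a unit vector. Then $\log\|s_j^{-1}hs_jv\|$ is at least $\log\|h\|-2L$ for three quarters of the indices, and at least $-\log\|h^{-1}\|-2L$ for all of them. The same holds with $h$ and $h^{-1}$ exchanged. Therefore
$$\int\log\|gv\|\dd\nu(g)\geq\tfrac14\big(\log\|h\|+\log\|h^{-1}\|\big)-2L\geq2L,$$
and so $\Lambda(\nu)\geq2L$. The words in the support of $\nu$ have length at most $K+2m\leq19L/R$. The result follows from Corollary \ref{comp}(c).
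\end{proof}

The bound is only logarithmic in the angle $e^{-L}$. Our first example shows that this is the right order, and shows how Theorem \ref{main} gives upper bounds.

\begin{exam}\label{eg1}
Let $A=\mathrm{diag}(e,e^{-1})$, let $O$ be the rotation through an angle $0<\epsilon<\frac1{20}$, and let $\mu$ be uniform on $\{A^{\pm1},O^{\pm1}\}$. Proposition \ref{eff} applies with $p=\frac14$ and $R=1$, with the four words $O^0,\ldots,O^3$, and with $L=-\log\sin(\epsilon/2)$.

For an upper bound put $b=\frac14\log(1/\epsilon)$ and use the gauge
$$\phi(v)=\frac1{2b}\int_{-b}^b\log\|A^sv\|\dd s .$$
We have $\phi\circ A-\phi=\frac1{2b}\int_0^1(\phi_0\circ A^{s+b}-\phi_0\circ A^{s-b})\dd s$, so (\ref{crude}) gives $[\phi\circ A-\phi]^2\leq1/b$. For $|s|\leq b$ we have $\|A^sOA^{-s}\|\leq1+\sqrt\epsilon$, so (\ref{crude}) also gives $[\phi\circ O-\phi]^2\leq2\sqrt\epsilon$. Altogether
$$\frac1{724\,|\log\sin(\epsilon/2)|}\leq\Lambda(\mu)\leq\frac1{\log(1/\epsilon)}+\frac{\sqrt\epsilon}2 .$$
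Letting $b\to\infty$ also shows that $\D(\delta_A)=0$, whereas $\Lambda(\delta_A)=1$. So symmetry is needed for the upper bound in (\ref{two}).
\end{exam}

\begin{exam}\label{eg2}
Let $k=\lfloor d/2\rfloor$ and let $\nu$ be a symmetric law on $\SL_2(\R)$ with $\Lambda(\nu)>0$. For $1\leq i\leq k$ let $\nu_i$ be the copy of $\nu$ which acts on the $i$th pair of coordinates of $\C^d$ and fixes the others. Then $\Lambda(\nu_i)=\Lambda(\nu)$. Under $\frac1k\sum_i\nu_i$ each block moves for a proportion $1/k$ of the time, so this law has exponent $\Lambda(\nu)/k$.

Thus the factor $(d-1)^2$ in Corollary \ref{comp}(b) cannot be replaced by anything smaller than $\lfloor d/2\rfloor$. In particular, for $d\geq4$ no infimum of linear functions of $\mu$ can equal $\Lambda(\mu)$ for all symmetric $\mu$. Any Dirichlet principle must lose a factor which grows with the dimension.
\end{exam}

\section{Further questions}\label{further}

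The ratio between the two bounds in (\ref{two}) is $(d-1)^2$, while Example \ref{eg2} only forces a ratio of order $d$. We do not know the correct order. In particular we do not know whether $\Lambda(\mu)\leq C\D(\mu)$ holds for symmetric laws with an absolute constant $C$.

The constant $c_d$ in Theorem \ref{nonstat}(b) is much smaller than the constant in part (a), because we embedded the flag manifold in a large projective space. A version of Proposition \ref{radon} on the flag manifold itself might give a polynomial constant. The exponent $\epsilon$ in part (b) comes from a compactness argument and is not explicit.

Finally, our proof relies on complex geometry even when the matrices are real. It is natural to ask whether Corollary \ref{comp} holds over non-archimedean local fields, and whether it holds for the drift of random walks on general Gromov hyperbolic spaces, where there is no Monge--Amp\`ere equation to solve.

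\end{document}
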